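\documentclass[11pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sc}{Sc}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\fU}{\mathfrak U}
\newcommand{\sU}{\mathsf U}
\newcommand{\nat}{\natural}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Uncountably many supersingular representations]{Uncountably many supersingular representations of $p$-adic reductive groups}
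\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

Let $G$ be a connected reductive $p$-adic group and $C$ an uncountable algebraically closed field of characteristic $p$. For each central character, we construct at least $|C|$ irreducible admissible supercuspidal (= supersingular) $C$-representations of $G$. The only exceptions are the groups whose simply connected cover has no isotropic simple factor other than $SL_2(\Qp)$; for them the number is finite.

\section{Introduction}

In this paper $F$ is a finite extension of $\Qp$ with uniformizer $\varpi$, $G={\bf G}(F)$ for a connected reductive $F$-group $\bf G$, and $C$ is an algebraically closed field of characteristic $p$. Representations of $G$ are smooth. We write $L^{alg}$ for an algebraic closure of a field $L$. A $C$-representation \emph{descends} to a subfield $C_0$ if it is isomorphic to the scalar extension of a $C_0$-representation.

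\bigskip
The classification \cite{AHHV} expresses the irreducible admissible $C$-representations of $G$ in terms of the supercuspidal representations of its Levi subgroups. Supercuspidal means irreducible, admissible, and not occurring in the parabolic induction of an irreducible admissible representation of a proper Levi subgroup; this is equivalent to supersingular. For a smooth character $\omega$ of the center $Z(G)$, let $\Sc_C(G,\omega)$ be the set of isomorphism classes of supercuspidal $C$-representations with central character $\omega$. Its complex analogue is countable. In characteristic $p$ the closest earlier results are the following.

\smallskip
$GL_2(\Qp)$ and $SL_2(\Qp)$: the set is finite \cite{BL}, \cite{Br}, \cite{Abd}.

$GL_2(F)$: supercuspidal representations exist \cite{Pa}, and Breuil and Pa\v sk\=unas \cite{BP} found infinite families of them for $F\neq\Qp$ unramified. These constructions use diagrams on the tree.

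General $G$: Vign\'eras \cite{V} constructed one supercuspidal representation for $\bf G$ absolutely simple adjoint, apart from $PGL_m(D)$ and some unitary groups of rank $1$. Herzig, Kozio\l{} and Vign\'eras \cite{HKV} extended this to every $\bf G$.

\smallskip
Recent work in higher rank produces non-admissible representations \cite{FLLMR}, \cite{Ko}. We know of no simple group of rank $\geq 2$ for which $\Sc_C(G,\omega)$ was shown to be uncountable.

\bigskip
Write the simply connected cover of the derived group as ${\bf G}^{sc}=\prod_i R_{F_i/F}({\bf G}_i)$, with ${\bf G}_i$ absolutely almost simple over $F_i$. We call $G$ \emph{exceptional} if $F_i=\Qp$ and ${\bf G}_i\simeq {\bf SL}_2$ whenever ${\bf G}_i$ is isotropic.

\begin{theorem}\label{thm main}
Let $\omega:Z(G)\to C^*$ be a smooth character and $C_0\subset C$ an algebraically closed subfield containing its values.

a) If $G$ is not exceptional and $C$ is uncountable, then
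$$|C|\leq |\Sc_C(G,\omega)|\leq |C|^{\aleph_0}.$$
In particular $|\Sc_C(G,\omega)|=2^{\aleph_0}$ when $|C|=2^{\aleph_0}$, for instance when $C=\Fp((x))^{alg}$.

b) If $G$ is not exceptional, $C$ has infinite transcendence degree over $\Fp$ and $C_0\neq C$, then some element of $\Sc_C(G,\omega)$ does not descend to $C_0$.

c) If $G$ is exceptional, then $\Sc_C(G,\omega)$ is finite and its elements descend to $C_0$.
\end{theorem}

Part c) is an easy consequence of the classification for $SL_2(\Qp)$; it shows that the hypothesis on $G$ in a) and b) is optimal. Part a) follows from b), and b) reduces to the case where $\bf G$ is absolutely almost simple, simply connected and isotropic (\S\ref{S red}). \emph{We make this assumption on $\bf G$ from now until the end of \S\ref{S field}.}

\bigskip
Let $\bf T$ be a maximal split torus, $\Phi$ its root system, and $B=ZU$ a minimal parabolic subgroup, where $Z$ is the centralizer of $T$. We call a representation $\Pi$ \emph{acyclic} if $H^j(A,\Pi)=0$ for all $j>0$ and all compact subgroups $A$. An \emph{exponent} of an admissible representation $\Pi$ is a homomorphism $\chi:X_*(T)\to C^*$ such that the ordinary part $\Ord^0(U,\Pi)$ (see \S\ref{S ord}) contains a non-zero vector on which each $\lambda(\varpi)$ acts by $\chi(\lambda)$. We call $\chi$ \emph{singular} if $\chi(\alpha^\vee)^{p-1}=1$ for some $\alpha\in\Phi$, and \emph{regular} otherwise.

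The proof combines a local and a global statement.

\begin{proposition}\label{prop local} {\rm [Descent criterion]}
Assume $G\neq SL_2(\Qp)$. Let $\Pi$ be an acyclic admissible $C$-representation of $G$ and $C_0\subset C$ an algebraically closed subfield. If all the supercuspidal subquotients of $\Pi$ descend to $C_0$, then the regular exponents of $\Pi$ take their values in $C_0$.
\end{proposition}

\begin{proposition}\label{prop global} {\rm [Transcendental exponent]}
Let $\omega$ be a character of the finite group $Z(G)$ with values in $\Fp^{alg}$. There is an acyclic admissible representation of $G$ over $\Fp((x))^{alg}$ on which the prime-to-$p$ part of $Z(G)$ acts by $\omega$, and which has a regular exponent taking a value transcendental over $\Fp$.
\end{proposition}

For Prop. \ref{prop local}, we form a complex out of $\Pi$ and of the representations parabolically induced from its ordinary parts. It is modelled on the duality complexes of Deligne--Lusztig \cite{DL} and Aubert \cite{Au}, with the Jacquet functors replaced by Emerton's functors \cite{Em1}, \cite{Em2}. We compute its derived ordinary parts with the Bruhat filtration, in the manner of Hauseux \cite{Ha} and Heyer \cite{He2}. For a maximal parabolic subgroup they vanish in degrees $\leq 0$, up to constituents of singular principal series. This fails for $SL_2(\Qp)$, and it is the only place where that group is excluded. It follows that the cohomology of the complex is controlled by the supercuspidal subquotients of $\Pi$. On the other hand, that cohomology remembers the exponents of $\Pi$.

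The representations of \cite{V} are found in the space of functions on $\Gamma\backslash G$, for a discrete cocompact subgroup $\Gamma$. That space descends to $\Fp$, so it cannot give Prop. \ref{prop global}. We take instead a lattice in $G\times G^\nat$ for a second $p$-adic group $G^\nat$, and automorphic forms of finite slope for $G^\nat$ with a weight in a local field of characteristic $p$. Such forms are those of the boundary of eigenvarieties \cite{LWX}, \cite{JN}; our Banach modules are a simple case of those of Johansson and Newton. The group $G$ acts smoothly on them. To see that an exponent is transcendental, we expand Fredholm determinants as Euler products of Ihara type \cite{Ih} and prove that these products are multiplicatively independent.

\bigskip
The method has limits. It does not decide whether $\Sc_C(G,\omega)$ is uncountable for $C=\Fp^{alg}$, and it does not determine its cardinality when $|C|<|C|^{\aleph_0}$. It also needs $F$ of characteristic $0$, since we use that quotients of admissible representations are admissible.

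\section{Ordinary parts}\label{S ord}

This section collects what we need about admissible representations and their derived ordinary parts.

Let $\Delta$ be the set of simple roots, $r=|\Delta|$, and $W$ the Weyl group of $\Phi$. For $I\subset\Delta$, let $P_I=M_IN_I$ be the standard parabolic subgroup and $\bar P_I=M_I\bar N_I$ its opposite, so that $P_\emptyset=B$. Induction is not normalized.

The next fact comes from the noetherianity of Iwasawa algebras \cite{La}.

\begin{fact}\label{fact adm}
The admissible representations of $M_I$ are stable under subquotients and extensions. They satisfy the descending chain condition, and their cohomology spaces for a compact open subgroup are finite dimensional.
\end{fact}

An admissible representation $V$ therefore has a transfinite increasing filtration with irreducible quotients. Let $\mathcal F$ be a half exact functor between categories of representations which commutes with filtered colimits. Then every irreducible subquotient of $\mathcal F(V)$ is a subquotient of $\mathcal F(\tau)$ for some irreducible subquotient $\tau$ of $V$. We refer to this as \emph{d\'evissage}.

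\begin{lemma}\label{lem desc}
If an admissible $C$-representation descends to an algebraically closed subfield $C_0$, so do its irreducible subquotients.
\end{lemma}
\begin{proof}
An irreducible admissible $C_0$-representation has commutant $C_0$, hence stays irreducible over $C$. Apply d\'evissage to the scalar extension.
\end{proof}

Let $\rho$ be an irreducible admissible representation of $Z$. The central element $\lambda(\varpi)$ acts on it by a scalar $\chi_\rho(\lambda)$, and we call $\rho$ singular or regular when $\chi_\rho$ is. For $\alpha\in\Delta$, let $M'_\alpha$ be the group generated by the root groups $U_{\pm\alpha}$. Let $\Delta(\rho)$ be the set of $\alpha\in\Delta$ such that $\rho$ is trivial on $Z\cap M'_\alpha$. Since $\alpha^\vee(\varpi)\in M'_\alpha$, the set $\Delta(\rho)$ is empty for $\rho$ regular. For $I\subset\Delta(\rho)$, the representation $\rho$ extends to a representation $e_I(\rho)$ of $\bar P_I$ trivial on the root groups. As $\Phi$ is irreducible, the classification \cite{AHHV} gives:

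\begin{fact}\label{fact class}
a) For $I\subset\Delta(\rho)$, the representation $\Ind_{\bar P_I}^Ge_I(\rho)$ has finite length and has an irreducible quotient $\tau_I$. The composition factors of the kernel are the $\tau_{I'}$ with $I\subsetneq I'\subset\Delta(\rho)$.

b) If $\rho$ is regular, then $\Ind_{\bar B\cap M_I}^{M_I}\rho$ is irreducible for all $I\subset\Delta$.

c) An irreducible admissible representation of $G$ which is not supercuspidal is either $e_\Delta(\rho)$ for some $\rho$ with $\Delta(\rho)=\Delta$, or a quotient of $\Ind_{\bar P_J}^G\sigma$ with $|J|=r-1$ and $\sigma$ admissible.
\end{fact}

Let $N$ be the group of $F$-points of a unipotent $F$-group. It is the increasing union of its compact open subgroups $N_0$. For a representation $V$ of $N$, put
$$\Ord^j(N,V)=\varinjlim_{N_0}H^j(N_0,V),$$
the transition maps being the corestrictions. If $V$ is a representation of a group $Q$ in which $N$ is closed and normal, this is a representation of $Q/N$. These functors commute with filtered colimits and with scalar extension. They form a $\delta$-functor vanishing on acyclic representations for $j>0$, so they are the right derived functors of $\Ord^0$. For a bounded complex we write $\Ord^j$ for the hypercohomology.

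\begin{lemma}\label{lem ord}
a) If $V$ is an acyclic representation of $Q$, then $\Ord^0(N,V)$ is an acyclic representation of $Q/N$. For a normal algebraic subgroup $N_1$ of $N$ and any representation $V$ of $N$, there is a natural spectral sequence
$$\Ord^i(N/N_1,\Ord^j(N_1,V))\Rightarrow\Ord^{i+j}(N,V).$$

b) Assume that $N\subset G$ is normalized and contracted by an element of $T$, and acts trivially on $V$. Then $\Ord^j(N,V)=0$ for $j\neq\dim_{\Qp}N$. In degree $\dim_{\Qp}N$ it is $V\otimes\delta$, for a character $\delta$ of $Q$ with values in $\Fp^*$.

c) Let $P$ and $Q=LN$ be parabolic subgroups, with $Z\subset P\cap L$. For a representation $V$ of $P\cap Q$, there is a natural isomorphism
$$\Ord^j(N,\cInd_{P\cap Q}^QV)\simeq\Ind_{P\cap L}^L\Ord^j(P\cap N,V).$$
\end{lemma}
\begin{proof}
a) Let $A\subset Q$ be a compact subgroup. The $N_0$ normalized by $A$ and containing $A\cap N$ are cofinal, and $H^j(AN_0/N_0,V^{N_0})=H^j(AN_0,V)$ when $V$ is acyclic or $j=0$. This gives the first assertion, and also $\Ord^0(N,-)=\Ord^0(N/N_1,\Ord^0(N_1,-))$. The spectral sequence is that of a composite functor.

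b) The groups $N_0$ are Poincar\'e groups of dimension $d=\dim_{\Qp}N$ \cite{La}. On cohomology with coefficients in $\Fp$, corestriction in degree $j$ is dual to restriction in degree $d-j$. Restriction is bijective in degree $0$. If $z$ contracts $N$, restriction from $N_0$ to $z^nN_0z^{-n}$ is zero in positive degrees for $n$ large, and hence so is restriction from $z^{-n}N_0z^n$ to $N_0$.

c) We have $P\cap Q=(P\cap L)(P\cap N)$. Put $V_1=\cInd_{P\cap Q}^{(P\cap L)N}V$. The functions supported on $(P\cap Q)N_0$ form the representation $\Ind_{P\cap N_0}^{N_0}V$ of $N_0$, and these subspaces exhaust $V_1$. By Shapiro's lemma,
$$\Ord^j(N,V_1)=\varinjlim H^j(N_0,\Ind_{P\cap N_0}^{N_0}V)=\varinjlim H^j(P\cap N_0,V).$$
The transition maps on the right are the corestrictions, by the double coset formula. So $\Ord^j(N,V_1)=\Ord^j(P\cap N,V)$.

Evaluation at $1$ induces an $L$-equivariant map from $\Ord^j(N,\Ind_{(P\cap L)N}^QV_1)$ to $\Ind_{P\cap L}^L\Ord^j(N,V_1)$. Choose a compact open subgroup $L_0$ with $L=(P\cap L)L_0$, and use only the $N_0$ normalized by $L_0$. Induction from $(P\cap L_0)N_0$ to $L_0N_0$ commutes with $H^j(N_0,-)$, so the map is bijective.
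\end{proof}

The next fact is due to Emerton \cite{Em1}, \cite{Em2} for finite coefficient fields. For any field, see \cite{He1} for a) and \cite{Vadj}, \cite{AHV} for b).

\begin{fact}\label{fact ord}
Let $I\subset I'\subset \Delta$ and $N=N_I\cap M_{I'}$.

a) If $V$ is an admissible representation of $M_{I'}$, the representations $\Ord^j(N,V)$ of $M_I$ are admissible.

b) On admissible representations, $\Ord^0(N,-)$ is right adjoint to $\Ind=\Ind_{\bar P_I\cap M_{I'}}^{M_{I'}}$, and the unit of the adjunction is an isomorphism. The unit is the composite
$$\Sigma\simeq\Ord^0(N,Y)\to\Ord^0(N,\Ind\Sigma),$$
where $Y\subset\Ind\Sigma$ is the space of functions supported on the open cell $(\bar P_I\cap M_{I'})N$.
\end{fact}

\section{A complex of induced representations}\label{S complex}

In this section $\Pi$ is an acyclic admissible $C$-representation of $G$. For $I\subset\Delta$, put
$$\Sigma_I=\Ord^0(N_I,\Pi),\qquad \cC_I=\Ind_{\bar P_I}^G\Sigma_I .$$
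The representation $\Sigma_I$ of $M_I$ is admissible and acyclic, and $\cC_\Delta=\Pi$.

For $I\subset I'$ we have $\Sigma_I=\Ord^0(N_I\cap M_{I'},\Sigma_{I'})$, and inducing the counit gives a map $\cC_I\to\cC_{I'}$. By Fact \ref{fact ord} b), it is the only $G$-equivariant map compatible with the counits $\cC_I\to\Pi$ and $\cC_{I'}\to\Pi$. These maps are therefore transitive. With the usual signs, they form a complex of admissible representations
$$\cC:\qquad \cC_\emptyset\to\bigoplus_{|I|=1}\cC_I\to\cdots\to\bigoplus_{|I|=r-1}\cC_I\to\Pi,$$
where $\cC_I$ is placed in degree $|I|-r$.

Fix $J\subsetneq\Delta$ and put $d_J=\dim_{\Qp}N_J$. Let $W^J$ be the set of $w\in W$ of minimal length in $wW_J$, let $w_J$ be its longest element, and let $J^*=w_J(J)\subset\Delta$. Denote by $\cC(J^*)$ the similar complex of representations of $M_{J^*}$, with $\Ind_{\bar P_I\cap M_{J^*}}^{M_{J^*}}\Sigma_I$ in degree $|I|-r$ for $I\subset J^*$.

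\begin{proposition}\label{prop complex}
The representation $\Ord^i(N_J,\cC)$ of $M_J$ is obtained from $H^{i-d_J}(\cC(J^*))$ by conjugating by $w_J$ and twisting by a character with values in $\Fp^*$.
\end{proposition}

We first recall the Bruhat filtration. For $w\in W^J$, let $A(w)=\{\alpha\in\Delta\mid w^{-1}\alpha>0\}$. The $w\in W^J$ with $I\subset A(w)$ are the representatives of minimal length of $\bar P_I\backslash G/P_J$. The union of the corresponding cells $\bar P_IwP_J$ with $\ell(w)\leq n$ is open. For a representation $\Sigma$ of $M_I$, the functions supported on this union form the $n$-th step of a $P_J$-stable filtration of $\Ind_{\bar P_I}^G\Sigma$. The $n$-th graded piece is the direct sum, over the representatives $w$ of length $n$, of the representations
\begin{equation}\label{eq cell}
\cInd_{\bar P_I\cap Q}^{Q}\Sigma,\qquad Q=LN=wP_Jw^{-1},
\end{equation}
seen as representations of $P_J$ by conjugation.

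\begin{proof}
The map $\cC_I\to\cC_{I'}$ sends $f$ to a function whose value at $g$ depends only on the restriction of $f$ to $\bar P_{I'}g$. Hence it respects the filtrations, and the graded map respects the decomposition according to $w$. So $\cC$ has a filtration with graded pieces the complexes $\cC^w$, $w\in W^J$. The terms of $\cC^w$ are the representations $\cC^w_I$ given by \eqref{eq cell} with $\Sigma=\Sigma_I$, for $I\subset A(w)$.

Suppose $w\neq w_J$. There is $\alpha\in\Delta$ such that $w^{-1}\alpha$ is a root of $N_J$. Indeed, otherwise $w$ would send all the roots of $N_J$ to negative roots, and this characterizes $w_J$. Let $I\subset A(w)\setminus\{\alpha\}$ and $I'=I\cup\{\alpha\}$. We claim that $\cC_I^w\to\cC_{I'}^w$ induces isomorphisms on all $\Ord^j(N_J,-)$.

With the notation \eqref{eq cell}, $Q\cap M_{I'}$ is a standard parabolic subgroup of $M_{I'}$. By the choice of $\alpha$, its unipotent radical $N\cap M_{I'}$ contains $N_I\cap M_{I'}$. By transitivity of compact induction, our map is obtained by applying $\cInd_{\bar P_{I'}\cap Q}^Q$ to the restriction
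$$\epsilon:Y\to\Sigma_{I'}$$
of the counit to the functions supported on the open cell $(\bar P_I\cap M_{I'})(N_I\cap M_{I'})$. By Lemma \ref{lem ord} c), it suffices to show that $\epsilon$ induces isomorphisms on all $\Ord^j(\bar P_{I'}\cap N,-)$. The normal subgroup $\bar N_{I'}\cap N$ of $\bar P_{I'}\cap N$ acts trivially, and the quotient is $N\cap M_{I'}$. By Lemma \ref{lem ord} a) and b), we may replace $\bar P_{I'}\cap N$ by $N\cap M_{I'}$, and then by its normal subgroup $N_I\cap M_{I'}$. For this last group, $\Ord^0(\epsilon)$ is an isomorphism by Fact \ref{fact ord} b). The higher $\Ord^j$ vanish on $Y$ by Lemma \ref{lem ord} c), and on $\Sigma_{I'}$ by acyclicity. This proves the claim.

The complex $\cC^w$ is the cone of a map of complexes whose components are the maps of the claim. Hence $\Ord^i(N_J,\cC^w)=0$ for all $i$, and $\Ord^i(N_J,\cC)=\Ord^i(N_J,\cC^{w_J})$.

For $w=w_J$ we have $A(w)=J^*$ and $Q=\bar P_{J^*}$. So $\cC^{w_J}$ is the conjugate of $\cC(J^*)$, with $N_J$ acting trivially. We conclude with Lemma \ref{lem ord} b).
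\end{proof}

\section{Descent criterion}\label{S crit}

We now prove Prop. \ref{prop local}. The subfield $C_0$ is fixed.

\begin{definition}
An irreducible admissible representation of $M_I$ is \emph{negligible} if it descends to $C_0$, or if it is a subquotient of $\Ind_{\bar B\cap M_I}^{M_I}\rho$ for a singular $\rho$. An admissible representation is negligible if all its irreducible subquotients are.
\end{definition}

Singularity always refers to all the roots of $G$. Negligible representations are stable under subquotients, extensions, twists by characters with values in $\Fp^*$, and the conjugation by $w_J$ from $M_{J^*}$ to $M_J$. They are stable under parabolic induction, by d\'evissage and Lemma \ref{lem desc}.

\begin{lemma}\label{lem neg1}
If $V$ is a negligible representation of $G$, then $\Ord^j(N_J,V)$ is negligible for all $j$ and all $J\subsetneq\Delta$.
\end{lemma}
\begin{proof}
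By d\'evissage we may assume $V$ irreducible. If $V$ descends to $C_0$, so does $\Ord^j(N_J,V)$, and we apply Fact \ref{fact ord} a) and Lemma \ref{lem desc}.

Otherwise $V$ is one of the $\tau_I$ attached to a singular $\rho$. By Fact \ref{fact class} a) and descending induction on $I$, it suffices to treat $\Ind_{\bar P_I}^Ge_I(\rho)$, hence its graded pieces \eqref{eq cell}. The group $\bar P_I\cap N$ acts trivially on $e_I(\rho)$. By Lemma \ref{lem ord} b) and c), the only non-zero derived ordinary part of such a piece is
$$\Ind_{\bar P_I\cap L}^L(e_I(\rho)\otimes\delta)\subset\Ind_{\bar B\cap L}^L(\rho\otimes\delta).$$
Since $w\in W^J$, we have $w^{-1}(\bar B\cap L)w=\bar B\cap M_J$. The conjugate of $\rho\otimes\delta$ by $w$ is singular, because $\delta^{p-1}=1$.
\end{proof}

\begin{lemma}\label{lem neg2}
Let $V$ be an admissible representation of $G$ whose supercuspidal subquotients descend to $C_0$. If $\Ord^0(N_J,V)$ is negligible whenever $|J|=r-1$, then $V$ is negligible.
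\end{lemma}
\begin{proof}
Let $V_0$ be the largest negligible subrepresentation of $V$. Suppose $V_0\neq V$, and let $\tau\subset V/V_0$ be irreducible. Then $\tau$ is not negligible. So it is neither supercuspidal nor of the form $e_\Delta(\rho)$. By Fact \ref{fact class} c) and adjunction, it is a quotient of $\Ind_{\bar P_J}^G\Ord^0(N_J,\tau)$ for some $J$ with $|J|=r-1$.

Now $\Ord^0(N_J,\tau)$ embeds in the middle term of the exact sequence
$$\Ord^0(N_J,V)\to\Ord^0(N_J,V/V_0)\to\Ord^1(N_J,V_0).$$
The outer terms are negligible, by hypothesis and by Lemma \ref{lem neg1}. Hence $\tau$ is negligible, a contradiction.
\end{proof}

\begin{lemma}\label{lem neg3}
Assume $G\neq SL_2(\Qp)$, and let $\cC$ be as in \S\ref{S complex}. If $|J|=r-1$ and $i\leq0$, then $\Ord^i(N_J,\cC)$ is negligible.
\end{lemma}
\begin{proof}
The Dynkin diagram has connected subsets of all sizes $1,\dots,r$ containing the simple root outside $J$. Their sums are distinct roots of $N_J$, so $d_J\geq r$. The complex $\cC(J^*)$ lives in degrees $\geq-r$. By Prop. \ref{prop complex}, $\Ord^i(N_J,\cC)$ is therefore zero unless $i=0$ and $d_J=r$.

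In that case $r\geq2$, since $r=d_J=1$ means $G=SL_2(\Qp)$. We must show that $H^{-r}(\cC(J^*))$ is negligible. Choose $\alpha\in J^*$ and put $M=M_{\{\alpha\}}$. Then $H^{-r}(\cC(J^*))$ is contained in the representation of $M_{J^*}$ parabolically induced from the kernel $V$ of the counit
$$\Ind_{\bar B\cap M}^M\Sigma_\emptyset\to\Sigma_{\{\alpha\}}.$$
By Fact \ref{fact ord} b) and left exactness, $\Ord^0(U\cap M,V)=0$.

Decomposing $\Sigma_\emptyset$ into generalized eigenspaces for the $\lambda(\varpi)$, write $\Sigma_\emptyset=\Sigma^{reg}\oplus\Sigma^{sing}$. By d\'evissage and Fact \ref{fact class} b), an irreducible subrepresentation of $\Ind_{\bar B\cap M}^M\Sigma^{reg}$ has the form $\Ind_{\bar B\cap M}^M\rho$. It has a non-zero ordinary part, so it is not contained in $V$. Hence $V$ embeds in $\Ind_{\bar B\cap M}^M\Sigma^{sing}$, which is negligible.
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop local}]
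By d\'evissage, $\cC_I$ has no supercuspidal subquotient for $I\neq\Delta$. So the supercuspidal subquotients of all the $H^i(\cC)$ descend to $C_0$. Consider the spectral sequence
\begin{equation}\label{eq ss}
E_2^{j,i}=\Ord^j(N_J,H^i(\cC))\Rightarrow\Ord^{i+j}(N_J,\cC).
\end{equation}

We show by ascending induction on $i\leq0$ that $H^i(\cC)$ is negligible. Let $|J|=r-1$. The term $E_\infty^{0,i}$ is a quotient of $\Ord^i(N_J,\cC)$, hence negligible by Lemma \ref{lem neg3}. The quotient $E_2^{0,i}/E_\infty^{0,i}$ is a successive extension of subquotients of the $E_2^{k,i-k+1}$, $k\geq2$. These are negligible by the induction hypothesis and Lemma \ref{lem neg1}. So $E_2^{0,i}$ is negligible, and Lemma \ref{lem neg2} applies to $H^i(\cC)$.

Now take $J=\emptyset$ in \eqref{eq ss}. By Lemma \ref{lem neg1}, all the $\Ord^i(U,\cC)$ are negligible. By Prop. \ref{prop complex} with $i=d_\emptyset-r$, so is $\Sigma_\emptyset$. An exponent of $\Pi$ is equal to $\chi_\rho$ for an irreducible subrepresentation $\rho$ of $\Sigma_\emptyset$. If it is regular, then $\rho$ descends to $C_0$, and $\chi_\rho$ takes its values in $C_0$.
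\end{proof}

\section{Acyclic representations via discrete cocompact subgroups}\label{S forms}

In this section we construct the representations among which Prop. \ref{prop global} will be proved.

\medskip
1) {\it The lattice.} By Krasner's lemma and weak approximation, there is a totally real number field $L$ with two distinct places $v,v'$ such that $L_v\simeq F$ and $L_{v'}=\Qp$. By the theorem of Borel and Harder \cite[Thm. B]{BH}, forms of an absolutely almost simple simply connected group given at finitely many places come from a form over $L$. So there is an $L$-group $\mathcal G$ which is isomorphic to $\bf G$ at $v$, split at $v'$, and compact at the real places. Put $G^\nat=\mathcal G(L_{v'})$.

A $\{v,v'\}$-arithmetic subgroup $\Gamma$ of $\mathcal G(L)$ is discrete and cocompact in $G\times G^\nat$. We shrink it along the congruence subgroups at a prime different from $p$. Eventually it is torsion free, and eventually
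\begin{equation}\label{eq St}
\text{the complex Steinberg representation of $G\times G^\nat$ embeds in }C^\infty(\Gamma\backslash(G\times G^\nat),\mathbb C).
\end{equation}
Indeed, by the limit multiplicity formula, any square integrable representation occurs far enough along a tower of normal subgroups of finite index with trivial intersection; see \cite[Prop. 6.2 and its proof]{V}. We fix such a $\Gamma$.

Choose a Chevalley model of $G^\nat$ over $\Zp$, a split maximal torus $T^\nat$, and opposite maximal unipotent subgroups $U^\nat,\bar U^\nat$. Let $K^\nat$ be the principal congruence subgroup of level $p^2$. It is a uniform pro-$p$ group. Let $t\in T^\nat$ be the value at $p$ of a strictly dominant cocharacter. In $G$, let $\fU$ be a pro-$p$ Iwahori subgroup attached to an alcove of the apartment of $T$.

These compact groups have Iwahori decompositions. For such a group $K$ we write $K=K^+K^0K^-$, with $K^+$ in $U$ or $U^\nat$ and $K^0$ in $Z$ or $T^\nat$.

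\begin{lemma}\label{lem conj}
Let $(K,s)$ be $(K^\nat,t)$, or $(Z(G)\fU,\lambda(\varpi))$ with $\lambda\in X_*(T)$ strictly dominant. For $n\geq1$ we have $(KsK)^n=Ks^nK$, and each element of $Ks^nK$ is $K$-conjugate to an element of $s^nK^0$.
\end{lemma}
\begin{proof}
Conjugation by $s$ contracts $K^+$ and fixes $K^0$, and conjugation by $s^{-1}$ contracts $K^-$. Hence $(KsK)^n=Ks^nK=K^+s^nK^0K^-$.

An element $g$ of this set stabilizes the image of $K^+$ in the quotient of the group by the opposite minimal parabolic subgroup. The images of $K^+$ under the $g^m$ are nested cosets of $s^{nm}K^+s^{-nm}$, so $g$ has a fixed point there. After conjugating by $K^+$, we may assume $g=zu$ with $z\in s^nK^0$ and $u\in K^-$. The infinite product $y=\cdots(z^{-2}uz^2)(z^{-1}uz)u$ converges in $K^-$, and $g=y^{-1}zy$.
\end{proof}

\medskip
2) {\it The weight.} The elements $z\in K^{\nat0}$ such that $t^nz$ is conjugate in $G^\nat$ to an element of $\Gamma$, for some $n\geq1$, generate a countable subgroup $\Theta$ of the free $\Zp$-module $K^{\nat0}$. By Baire's theorem, there is a continuous homomorphism
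$$\nu:K^{\nat0}\to\Zp\quad\text{which is injective on }\Theta.$$
Let $k$ be a finite field containing the values of $\omega$. Put $R=k[[x]]$, $E=k((x))$, and $\kappa(z)=(1+x)^{\nu(z)}\in R^*$.

The monoid generated by $K^\nat$ and $t$ acts on the left on the compact set
$$K^\nat t^{\mathbb Z}\bar U^\nat/t^{\mathbb Z}\bar U^\nat\simeq K^{\nat+}\times K^{\nat0},$$
commuting with the right action of $K^{\nat0}$. It therefore acts on the measures on this set, and on their quotient
$$D=R[[K^\nat]]\otimes_{R[[K^{\nat0}K^{\nat-}]]}\kappa\ \simeq\ R[[K^{\nat+}]].$$
For $z\in K^{\nat0}$ and $n\geq0$, the element $t^nz$ acts as $\kappa(z)$ times the conjugation by $t^nz$.

For each positive root $\beta$ of $G^\nat$, let $u_\beta$ be a topological generator of the intersection of $K^\nat$ with the root group, and put $b_\beta=u_\beta-1$. The elements of $D$ are the series $\sum_ac_ab^a$ with $c_a\in R$, where $b^a=\prod_\beta b_\beta^{a_\beta}$ in a fixed order. We give $D$ the norm $\max_a|c_a||x|^{|a|}$, where $|a|=\sum_\beta a_\beta$. The completion $\cD$ of $D[1/x]$ is an $E$-Banach space with orthonormal basis $e_a=x^{-|a|}b^a$.

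\begin{lemma}\label{lem D}
a) The action of $g\in K^\nat$ extends to $\cD$, and $\|g-1\|\leq|x|$.

b) For $n\geq1$ and $z\in K^{\nat0}$, the action of $t^nz$ extends to a compact operator on $\cD$, and $\det(1-Xt^nz)=1-\kappa(z)X$.
\end{lemma}
\begin{proof}
a) Let $\mathfrak m$ be the maximal ideal of $R[[K^\nat]]$. Complete the $u_\beta$ to an ordered basis $(g_i)$ of $K^\nat$, using bases of $K^{\nat0}$ and $K^{\nat-}$. As $K^\nat$ is uniform, $\mathfrak m^n$ is topologically spanned over $k$ by the ordered monomials of degree $\geq n$ in $x$ and the $g_i-1$ \cite[Thm. 7.24]{DDMS}. Since $\kappa\equiv1$ modulo $x$, the ball of radius $|x|^n$ in $D$ is $\mathfrak m^nD$. Finally, $g-1\in\mathfrak m$.

b) Conjugation by $t^nz$ sends $u_\beta$ into $u_\beta^{p\Zp}$, hence $b_\beta$ into $b_\beta^pk[[b_\beta]]$. So $\|t^nz\,e_a\|\leq|x|^{(p-1)|a|}$, which gives compactness. Moreover $t^nz\,e_0=\kappa(z)e_0$, while for $a\neq0$ the vector $t^nz\,e_a$ involves only the $e_{a'}$ with $|a'|>|a|$.
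\end{proof}

\medskip
3) {\it Forms of finite slope.} Let $\cB$ be the space of functions $f:\Gamma\backslash(G\times G^\nat)\to\cD$ which are right invariant under an open subgroup of $G$ and satisfy $f(yg)=g^{-1}f(y)$ for $g\in K^\nat$. It is a smooth representation of $G$ by right translation.

For a compact open subgroup $K$ of $G$, the group $\Gamma$ acts freely on $(G\times G^\nat)/(K\times K^\nat)$, with finitely many orbits. So $\cB^K$ is a finite direct sum of copies of $\cD$. Moreover $\cB^{K'}$ is a free $E[K/K']$-module when $K'$ is open and normal in $K$. The operator
$$(\sU f)(y)=\sum_{g\in K^\nat tK^\nat/K^\nat}gf(yg)$$
commutes with $G$ and is compact on each $\cB^K$. Let $\cB_\omega$ be the direct summand of $\cB$ on which the prime-to-$p$ part of $Z(G)$ acts by $\omega$.

\begin{proposition}\label{prop acyc}
Let $E'/E$ be a finite extension and $u\in E'^*$. The generalized eigenspace $\Pi_u$ of $\sU$ in $E'\otimes_E\cB_\omega$, for the eigenvalue $u$, is an acyclic admissible representation of $G$.
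\end{proposition}
\begin{proof}
By Riesz theory \cite[Prop. 12]{Se}, $\Pi_u^{K'}$ is finite dimensional and has a canonical complement in $E'\otimes_E\cB_\omega^{K'}$. This complement is stable under $K/K'$. So $\Pi_u^{K'}$ is projective over $E'[K/K']$, hence cohomologically trivial. A compact subgroup $A$ lies in some $K$, and
$$H^j(A,\Pi_u)=\varinjlim_{K'}H^j(AK'/K',\Pi_u^{K'})=0\qquad\text{for }j>0.\qedhere$$
\end{proof}

For $\lambda\in X_*(T)$ dominant and $z=\lambda(\varpi)$, consider the Hecke operator
$$h_\lambda f=\sum_{g\in\fU^+/z\fU^+z^{-1}}gzf$$
on $\fU$-invariants. We have $h_\lambda h_\mu=h_{\lambda+\mu}$. On $\cB_\omega^\fU$ these operators have norm $\leq1$ and commute with $\sU$.

Triangularize them over $E^{alg}$ on all the spaces $\Pi_u^\fU$. We obtain a finite or infinite sequence of pairs $(\chi_i,u_i)$, where $\chi_i$ is a multiplicative function on the dominant monoid and $u_i$ tends to $0$. We have
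\begin{equation}\label{eq spec}
\mathsf D_\lambda(X):=\det(1-Xh_\lambda\sU\mid\cB_\omega^\fU)=\prod_i\bigl(1-\chi_i(\lambda)u_iX\bigr).
\end{equation}
Indeed, on the Riesz complement of the $\Pi_u^\fU$ with $|u|>\varepsilon$, the operator $\sU$, and hence $h_\lambda\sU$, has spectral radius $\leq\varepsilon$. The determinant on that complement tends to $1$ as $\varepsilon\to0$.

Call $\chi_i$ \emph{ordinary} if $\chi_i(\lambda)\neq0$ for some strictly dominant $\lambda$. It then vanishes nowhere, and extends to a homomorphism on $X_*(T)$.

\begin{lemma}\label{lem exp}
a) An ordinary $\chi_i$ is an exponent of the scalar extension of $\Pi_{u_i}$ to $E^{alg}$.

b) There is $\mu_0\in X_*(T)\setminus\{0\}$ such that $\chi_i(\mu_0)=1$ for every ordinary $\chi_i$ with values in $k^{alg}$.
\end{lemma}
\begin{proof}
a) Let $f\neq0$ be a $\fU$-invariant eigenvector with eigenvalues $\chi_i$. The map from the $\fU^+$-invariants to $\Ord^0(U,-)$ carries $h_\lambda$ to the action of $z=\lambda(\varpi)$. For $\lambda$ strictly dominant, the groups $z^{-n}\fU^+z^n$ exhaust $U$, and the corestriction of $f$ to them is $z^{-n}h_\lambda^nf\neq0$. So the image of $f$ is not zero.

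b) Fix $\lambda$ strictly dominant. The space $\cB_\omega^\fU$ is a finite sum of copies of $\cD$, on which $h_\lambda$ acts by a matrix with entries in $k[K^\nat]$. As $k$ is finite, there is $m\geq1$ such that the entries of $h_\lambda^m-h_\lambda^{2m}$ lie in the augmentation ideal. By Lemma \ref{lem D} a), $|\chi_i(\lambda)^m-\chi_i(\lambda)^{2m}|<1$ for all $i$. If $\chi_i(\lambda)$ is a non-zero element of $k^{alg}$, this forces $\chi_i(\lambda)^m=1$. Take $\mu_0=m\lambda$.
\end{proof}

\section{Euler products and transcendental exponents}\label{S euler}

Prop. \ref{prop global} will follow from:

\begin{proposition}\label{prop key} {\rm [Key result]}
The series $\mathsf D_\lambda$, for $\lambda\in X_*(T)$ strictly dominant, are multiplicatively independent.
\end{proposition}

We begin by expanding $\mathsf D_\lambda$ as an Euler product. Put $\mathsf K=Z(G)\fU\times K^\nat$ and $s=(\lambda(\varpi),t)$. Extend $\omega$ to the monoid generated by $Z(G)\fU$ and $\lambda(\varpi)$ by giving it the value $\omega(\zeta)$ on $\zeta\,\fU\lambda(\varpi)^n\fU$, for $\zeta\in Z(G)$. This is well defined, by the Bruhat decomposition and because $\omega$ is trivial on elements of $p$-power order. Let an element $(g,g^\nat)$ of $\bigcup_{n\geq0}\mathsf Ks^n\mathsf K$ act on $\cD$ by $\omega(g)^{-1}g^\nat$.

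Choose representatives $\mathcal Y$ for the finite set $\Gamma\backslash(G\times G^\nat)/\mathsf K$. Evaluation identifies $\cB_\omega^\fU$ with $\cD^{\mathcal Y}$. For $y\in\mathcal Y$, each coset in $\mathsf Ks\mathsf K/\mathsf K$ contains a unique element $g_e$ such that $yg_e\in\Gamma y'$ for some $y'\in\mathcal Y$. We regard $e$ as an edge from $y$ to $y'$ in a finite directed graph, which depends on $\lambda$. Then
$$(h_\lambda\sU f)(y)=\sum_{e:y\to y'}g_ef(y').$$

Let $\mathcal P_\lambda$ be the set of closed paths in this graph which are not powers of shorter ones, taken up to rotation. For $c=e_1\cdots e_n\in\mathcal P_\lambda$, put $n_c=n$ and $g_c=g_{e_1}\cdots g_{e_n}$. This element is conjugate in $G\times G^\nat$ to an element $\gamma_c$ of $\Gamma$. By Lemma \ref{lem conj}, it is $\mathsf K$-conjugate to
\begin{equation}\label{eq gc}
(\zeta_c\lambda(\varpi)^{n_c}a_c,\ t^{n_c}z_c),\qquad\zeta_c\in Z(G),\ a_c\in\fU^0,\ z_c\in\Theta.
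\end{equation}
Put $\xi_c=\nu(z_c)/n_c\in\Qp$.

Amitsur's formula \cite{Am} states that, for square matrices $A_e$ over a commutative ring,
$$\det\Bigl(1-X\sum_e A_e\Bigr)=\prod\det(1-X^nA_{e_1}\cdots A_{e_n}),$$
the product being over the primitive words up to rotation. It extends to compact operators, by continuity of the Fredholm determinant \cite{Se}. In our situation only closed paths contribute, and Lemma \ref{lem D} b) gives
\begin{equation}\label{eq euler}
\mathsf D_\lambda(X)=\prod_{c\in\mathcal P_\lambda}\bigl(1-\omega(\zeta_c)^{-1}\kappa(z_c)X^{n_c}\bigr)=\prod_{\xi\in\Qp}F_{\lambda,\xi}\bigl((1+x)^\xi X\bigr).
\end{equation}
Here $(1+x)^\xi$ lies in $\bigcup_jk[[x^{1/p^j}]]$, and
$$F_{\lambda,\xi}(X)=\prod_{c\in\mathcal P_\lambda,\ \xi_c=\xi}\bigl(1-\omega(\zeta_c)^{-1}X^{n_c}\bigr)\in1+Xk[[X]].$$

\begin{lemma}\label{lem unique}
Let $(F_\xi)_{\xi\in\Qp}$ be a family in $1+Xk[[X]]$ such that, for each $n$, almost all $F_\xi$ are congruent to $1$ modulo $X^n$. If $\prod_\xi F_\xi((1+x)^\xi X)=1$, then $F_\xi=1$ for all $\xi$.
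\end{lemma}
\begin{proof}
Suppose not. If all the $F_\xi$ lie in $k[[X^p]]$, their $p$-th roots satisfy the same hypotheses. After finitely many such steps, some derivative $F'_\xi$ is non-zero. Write $XF'_\xi/F_\xi=\sum_{n\geq1}c_{\xi,n}X^n$. The logarithmic derivative of the product vanishes, so for each $n$ the finite sum $\sum_\xi c_{\xi,n}(1+x)^{n\xi}$ is zero.

The elements $(1+x)^\eta$, $\eta\in\Qp$, are linearly independent over $k$, because the group ring of $p^{-j}\Zp$ embeds in its Iwasawa algebra $k[[x^{1/p^j}]]$. Hence all the $c_{\xi,n}$ vanish, a contradiction.
\end{proof}

\begin{lemma}\label{lem sep}
Let $c\in\mathcal P_\lambda$ and $c'\in\mathcal P_{\lambda'}$ satisfy $\xi_c=\xi_{c'}$, and let $m$ be the least common multiple of $n_c$ and $n_{c'}$. Then $\lambda=\lambda'$ and $\omega(\zeta_c)^{m/n_c}=\omega(\zeta_{c'})^{m/n_{c'}}$.
\end{lemma}
\begin{proof}
As $\nu$ is injective on $\Theta$, we have $z_c^{m/n_c}=z_{c'}^{m/n_{c'}}$. By \eqref{eq gc}, the elements $\gamma=\gamma_c^{m/n_c}$ and $\gamma'=\gamma_{c'}^{m/n_{c'}}$ of $\mathcal G(L)$ are conjugate in $G^\nat$. They are therefore conjugate over $L^{alg}$, hence in ${\bf G}(F^{alg})$.

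Choose over $F^{alg}$ a Borel subgroup contained in $\bf B$ and a maximal torus of it containing $\bf T$. Consider the irreducible algebraic representation of highest weight $\eta$. The element $a_c$ commutes with $\lambda(\varpi)$ and lies in a pro-$p$ group, so its eigenvalues are principal units. By \eqref{eq gc}, each eigenvalue of $\gamma$ is the product of $\eta(\zeta_c)^{m/n_c}$, a power of $\varpi$ and a principal unit. The largest exponent of $\varpi$ which occurs is $m\langle\eta,\lambda\rangle$.

Comparing with $\gamma'$ for all $\eta$, we find that $\lambda=\lambda'$ and that $\zeta_c^{m/n_c}\zeta_{c'}^{-m/n_{c'}}$ has $p$-power order.
\end{proof}

\begin{lemma}\label{lem nontriv}
For each strictly dominant $\lambda$, there is $\xi$ with $F_{\lambda,\xi}\neq1$.
\end{lemma}
\begin{proof}
Let $\mathcal A=C^\infty(\Gamma\backslash(G\times G^\nat),\Fp)$. The operator $h=\sum_{g\in\mathsf Ks\mathsf K/\mathsf K}g$ on $\mathcal A^{\mathsf K}=\Fp^{\mathcal Y}$ is the adjacency matrix of our graph. We show that it is not nilpotent.

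Let $\mathfrak B\supset\mathsf K$ be an Iwahori subgroup attached to the apartment of $T\times T^\nat$. By \eqref{eq St}, the operator $\sum_{g\in\mathfrak Bs\mathfrak B/\mathfrak B}g$ has the eigenvalue $1$ or $-1$ on the complex functions on $\Gamma\backslash(G\times G^\nat)/\mathfrak B$. Its matrix is integral. Reducing a primitive integral eigenvector modulo $p$, we get an eigenvector $f\neq0$ in $\mathcal A^{\mathfrak B}$.

Put $\mathfrak B_m=s^m\mathfrak B^+s^{-m}$. For $m$ large, $\mathsf K\cap s^m\mathfrak Bs^{-m}=\mathfrak B_m\mathsf K^0\mathsf K^-$, so the vector $f'=\sum_{g\in\mathsf K^+/\mathfrak B_m}gs^mf$ is $\mathsf K$-invariant. For all $n\geq0$,
$$\sum_{g\in\mathfrak B^+/\mathsf K^+}gh^nf'=\sum_{g\in\mathfrak B^+/\mathfrak B_{m+n}}gs^{m+n}f=\pm f\neq0.$$
Thus $h$ is not nilpotent, and by Amitsur's formula $\prod_{c\in\mathcal P_\lambda}(1-X^{n_c})=\det(1-Xh)\neq1$. Choose $\xi$ such that $F(X)=\prod_{\xi_c=\xi}(1-X^{n_c})$ is not $1$.

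The $\mathbb Z$-linear relations between the integers $n_c$, for $\xi_c=\xi$, are generated by those involving two of them; this is clear after localizing at each prime. By Lemma \ref{lem sep}, the rule $n_c\mapsto\omega(\zeta_c)^{-1}$ therefore defines a homomorphism on a subgroup of $\mathbb Z$. So there is $\theta\in(k^{alg})^*$ with $\omega(\zeta_c)^{-1}=\theta^{n_c}$ for all these $c$. Then $F_{\lambda,\xi}(X)=F(\theta X)\neq1$.
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop key}]
Suppose that a finite product $\prod_\lambda\mathsf D_\lambda^{m_\lambda}$, with $m_\lambda\in\mathbb Z$, is equal to $1$. By \eqref{eq euler} and Lemma \ref{lem unique}, $\prod_\lambda F_{\lambda,\xi}^{m_\lambda}=1$ for all $\xi$. Given $\lambda$, choose $\xi$ with $F_{\lambda,\xi}\neq1$ (Lemma \ref{lem nontriv}). By Lemma \ref{lem sep}, $F_{\lambda',\xi}=1$ for $\lambda'\neq\lambda$. So $F_{\lambda,\xi}^{m_\lambda}=1$, and $m_\lambda=0$ because $1+Xk[[X]]$ is torsion free.
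\end{proof}

\begin{proof}[Proof of Prop. \ref{prop global}]
By Prop. \ref{prop acyc} and Lemma \ref{lem exp} a), it suffices to find an ordinary $\chi_i$ which is regular and does not take all its values in $k^{alg}$. Suppose there is none.

Let $\mu_0$ be as in Lemma \ref{lem exp} b), and let $\mu_1,\dots,\mu_n$ be the cocharacters $(p-1)\alpha^\vee$, $\alpha\in\Phi$. Then each ordinary $\chi_i$ takes the value $1$ on some $\mu_j$. Choose $\lambda_0$ so dominant that $\lambda_S=\lambda_0+\sum_{j\in S}\mu_j$ is strictly dominant for every $S\subset\{0,\dots,n\}$. For every $i$,
$$\prod_S\bigl(1-\chi_i(\lambda_S)u_iX\bigr)^{(-1)^{|S|}}=1.$$
Indeed, all the factors are $1$ if $\chi_i$ is not ordinary. If $\chi_i$ is ordinary and $\chi_i(\mu_j)=1$, the factors indexed by $S$ and $S\cup\{j\}$ cancel, for $j\notin S$.

By \eqref{eq spec}, $\prod_S\mathsf D_{\lambda_S}^{(-1)^{|S|}}=1$. This relation is not trivial, because
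$$\sum_S(-1)^{|S|}e^{\lambda_S}=e^{\lambda_0}\prod_j(1-e^{\mu_j})$$
is non-zero in the domain $\mathbb Z[X_*(T)]$. This contradicts Prop. \ref{prop key}.
\end{proof}

\section{Change of coefficient field}\label{S field}

We deduce Thm. \ref{thm main} b) for the simple groups $G\neq SL_2(\Qp)$ considered so far. The following lemma holds for any reductive $G$.

\begin{lemma}\label{lem count}
An admissible representation over an algebraically closed field descends to a countable algebraically closed subfield. There are at most $|C|^{\aleph_0}$ isomorphism classes of admissible $C$-representations.
\end{lemma}
\begin{proof}
An admissible representation has a finite or countable basis. By smoothness, each basis vector has a countable orbit, so the matrices of the elements of $G$ have countably many entries in all. The representation is determined by the matrices of the elements of a countable dense subset of $G$.
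\end{proof}

Let $C_0\subsetneq C$ and $\omega$ be as in Thm. \ref{thm main} b). Take $\Pi$, a regular exponent $\chi$, and a transcendental value $a$ of $\chi$, as in Prop. \ref{prop global}. By the lemma, $\Pi$ descends to a countable algebraically closed field $E_0$ containing the values of $\chi$. As $C$ has infinite transcendence degree, there is an embedding $E_0\to C$ over $\Fp^{alg}$ sending $a$ outside $C_0$.

Cohomology and ordinary parts commute with scalar extension. We thus obtain an acyclic admissible $C$-representation with a regular exponent taking a value outside $C_0$. By Prop. \ref{prop local}, it has a supercuspidal subquotient which does not descend to $C_0$. The $p$-part of $Z(G)$ acts trivially on any irreducible $C$-representation, so this subquotient has central character $\omega$.

\section{Reduction to an almost simple simply connected group}\label{S red}

Now $\bf G$ is any connected reductive $F$-group, and we finish the proof of Thm. \ref{thm main}. The argument is parallel to the reduction in \cite[\S9]{V}.

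\begin{fact}\label{fact red}
a) An irreducible admissible representation $\pi$ of $G$ is supercuspidal if and only if $\Ord^0(N,\pi)$ and the coinvariants $\pi_N$ vanish for the unipotent radical $N$ of every proper parabolic subgroup \cite[\S6]{AHV}.

b) The supercuspidal representations of a finite product of groups are the tensor products of supercuspidal representations of the factors \cite[Prop. 9.2]{V}.
\end{fact}

Put $G_i={\bf G}_i(F_i)$ and let $\iota:G^{sc}=\prod_iG_i\to G$ be the natural map. It identifies the unipotent radicals of the parabolic subgroups of the two groups. The subgroup $G_0=Z(G)\iota(G^{sc})$ is open and normal of finite index in $G$, and $\iota^{-1}(Z(G))=Z(G^{sc})$. So each $\sigma\in\Sc_C(G^{sc},\omega\circ\iota)$ defines a representation $\tilde\sigma$ of $G_0$ on which $Z(G)$ acts by $\omega$.

\begin{lemma}\label{lem red}
The elements of $\Sc_C(G,\omega)$ are the irreducible subrepresentations of the finite length representations $\Ind_{G_0}^G\tilde\sigma$, for $\sigma\in\Sc_C(G^{sc},\omega\circ\iota)$. As a representation of $G^{sc}$, such a subrepresentation is admissible and contains $\sigma$.
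\end{lemma}
\begin{proof}
Let $\pi$ be an irreducible admissible representation of $G$ with central character $\omega$. By Clifford theory, its restriction to $G_0$ is a finite direct sum of $G$-conjugate irreducible representations. These are irreducible and admissible for $G^{sc}$. By Fact \ref{fact red} a), $\pi$ is supercuspidal if and only if one of them, or equivalently each of them, is. We conclude by Frobenius reciprocity.
\end{proof}

\begin{proof}[Proof of Thm. \ref{thm main}]
A compact factor $G_i$ has an open normal pro-$p$ subgroup, hence finitely many irreducible representations. They are supercuspidal, they descend to $\Fp^{alg}$, and every central character occurs. The supercuspidal representations of $SL_2(\Qp)$ have the same three properties of finiteness, descent and central characters \cite{Abd}. (They are the constituents of the restrictions of the representations of $GL_2(\Qp)$ described in \cite{Br}, a description valid over any algebraically closed field of characteristic $p$.) Together with Fact \ref{fact red} b) and Lemmas \ref{lem red} and \ref{lem desc}, this proves c).

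For b), we may assume that $G_1$ is isotropic and different from $SL_2(\Qp)$. By \S\ref{S field} and the previous paragraph, each $G_i$ has a supercuspidal representation $\sigma_i$ with the central character given by $\omega\circ\iota$, and we can choose $\sigma_1$ not descending to $C_0$. Let $\pi\in\Sc_C(G,\omega)$ be attached to $\sigma=\bigotimes_i\sigma_i$ by Lemma \ref{lem red}. For a small compact open subgroup $K$ of $\prod_{i\neq1}G_i$, the space $\pi^K$ is an admissible representation of $G_1$ containing $\sigma_1$. If $\pi$ descended to $C_0$, so would $\pi^K$, and so would $\sigma_1$ by Lemma \ref{lem desc}. This proves b).

The upper bound in a) is Lemma \ref{lem count}. Suppose that $C$ is uncountable and that $|\Sc_C(G,\omega)|<|C|$. By Lemma \ref{lem count}, all the elements of $\Sc_C(G,\omega)$ then descend to one algebraically closed subfield $C_0$, containing the values of $\omega$, with $|C_0|<|C|$. This contradicts b).
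\end{proof}

\end{document}
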